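\documentclass[12pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsthm,amsmath,mathrsfs}
\usepackage{fullpage}
\usepackage{hyperref}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\makeatletter
\def\paragraph{\@startsection{paragraph}{4}%
  \z@{\medskipamount}{-\fontdimen2\font}%
  {\normalfont\bfseries}}
\makeatother

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\D}{\mathscr{D}}
\newcommand{\N}{\mathscr{N}}
\newcommand{\Qu}{\mathscr{Q}}
\newcommand{\E}{\mathscr{E}}
\newcommand{\B}{\mathfrak{B}}
\newcommand{\NS}{\mathrm{NS}}
\newcommand{\norm}[1]{\lVert#1\rVert}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{coro}{Corollary}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
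\newtheorem{defn}{Definition}

\title[Levi-flat hypersurfaces in every K3 surface]{Every K3 surface contains infinitely many Levi-flat hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Lequen proved that almost every K3 surface contains linear Levi-flat hypersurfaces whose Ahlfors classes are dense in the isotropic quadric. We show that every K3 surface contains real-analytic Levi-flat hypersurfaces defined by closed $1$-forms, and that their Ahlfors classes are dense in the nef part of this quadric. We determine when they can be chosen with dense leaves, and when they can moreover be chosen to be tori. Linearity cannot be kept: a Baire-generic K3 surface contains no linear Levi-flat hypersurface, and the exceptional set in Lequen's theorem has Hausdorff codimension exactly two. The proofs combine a stability result that needs no Diophantine condition with theorems of Ratner and Shah.
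\end{abstract}

\maketitle

\section{Introduction}

A real hypersurface $M$ of a complex surface is \emph{Levi-flat} if it is foliated by complex curves. In this paper all hypersurfaces are compact, connected and real-analytic. The basic question is which surfaces contain a Levi-flat hypersurface. An elliptic K3 surface does, since one can pull back a circle from the base. Kummer surfaces inherit examples from complex tori; see also \cite{Ohs}. Koike \cite{Koi} and Koike--Uehara \cite{KU1,KU2} found examples with dense leaves in other K3 surfaces, some of them projective, by a gluing construction which requires a Diophantine condition. Their hypersurfaces are \emph{linear}: they are analytically CR-isomorphic to the quotient of $\C\times\R$ by a lattice.

Lequen \cite{Leq} spread these examples over the period domain by ergodic theory. For a K3 surface $X$ with intersection form $q$, let $\Qu(X)$ be the quadric $\{q=0\}$ in $\PP(H^{1,1}(X,\R))$. A linear Levi-flat hypersurface has an \emph{Ahlfors class} in $\Qu(X)$, and Lequen's theorem says that these classes are dense in $\Qu(X)$ for almost every period. He also asks whether some K3 surface contains no linear Levi-flat hypersurface. A statement about almost every period gives no information on a given surface, nor on the projective ones, which form a null set.

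Our aim is a theorem that holds for every K3 surface. This forces us to allow the complex structure of the leaves to vary. We call a Levi-flat hypersurface $M$ \emph{transversely linear} if its foliation is defined by a nowhere vanishing closed real-analytic $1$-form $\eta$. The leaves are then all compact or all dense, and in the second case $M$ is \emph{irrational}. We call $M$ a \emph{Levi-flat torus} if some analytic diffeomorphism with $\R^3/\Z^3$ makes $\eta$ constant. Linear hypersurfaces are Levi-flat tori. The Ahlfors class of a transversely linear hypersurface is defined as in the linear case, and it always lies in the set $\N(X)\subset\Qu(X)$ of lines spanned by nef classes. One has $\N(X)=\Qu(X)$ when $X$ has no $(-2)$-curve. Let $\rho(X)$ be the Picard number, and let $P(X)\subset H^2(X,\R)$ be the plane spanned by the real and imaginary parts of the holomorphic $2$-form.

\begin{thm}\label{thm:main}
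Let $X$ be any K3 surface.
\begin{enumerate}
\item $X$ contains infinitely many transversely linear Levi-flat hypersurfaces, and their Ahlfors classes form a dense subset of $\N(X)$.
\item If $\rho(X)\leq19$, then $\N(X)$ has non-empty interior in $\Qu(X)$, and the Ahlfors classes of the irrational ones are dense in this interior. If $\rho(X)=20$, none of them is irrational.
\item Suppose that $\rho(X)\leq19$. If $P(X)$ contains no integral class of square $2$, the hypersurfaces in \textup{(2)} can be taken to be Levi-flat tori. If it contains one, then $X$ contains no irrational Levi-flat torus, and they can be taken to be Heisenberg nilmanifolds.
\end{enumerate}
\end{thm}

The second result answers Lequen's question and gives the exact dimension of the exceptional set in his theorem. The period domain $\D$ has real dimension $40$. Let $\E\subset\D$ be the set of periods for which the Ahlfors classes of linear Levi-flat hypersurfaces are not dense in $\Qu(X)$. Let $\E_0\subset\E$ be the set of periods for which there is no linear Levi-flat hypersurface at all.

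\begin{thm}\label{thm:linear}
\leavevmode
\begin{enumerate}
\item The set $\E$ has Hausdorff dimension $38$.
\item The set $\E_0$ contains a dense $G_\delta$ subset of $\D$, and has Hausdorff dimension $38$ in every non-empty open subset of $\D$.
\item In each degree, the period of almost every polarised K3 surface lies outside $\E$. The projective K3 surface with transcendental lattice $\left(\begin{smallmatrix}2&1\\1&4\end{smallmatrix}\right)$ contains no linear Levi-flat hypersurface.
\end{enumerate}
\end{thm}

The starting point is that certain Levi-flat hypersurfaces of elliptic K3 surfaces survive small deformations, whatever the arithmetic of the deformed foliation. Because the holomorphic $2$-form is closed, the small divisors cancel in the linearised equation. This cancellation, and the method of exploiting it by transverse holomorphic discs and a fixed point argument, are due to Chen, Filip, Sun, Tosatti and Zhang \cite{CFSTZ}, who use them near an anticanonical elliptic curve. We need a version in which the foliation changes with the period, the modulus of the elliptic fibres may vary, and the solution is real-analytic.

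Stability gives an open set of periods in place of Lequen's set of positive measure. We can then follow individual orbits, using Verbitsky's analysis \cite{Ver1,Ver2} of Ratner's theorem. When $P(X)$ contains a rational line the orbit is not dense, and a separate model is needed for each such line; we find these models among Inose's surfaces. The same division into cases appears in the proof that K3 surfaces are Oka \cite{OAI}, which builds on the approach of Xie--Zhao \cite{XZ}. There, conservation of the imaginary part of a symplectic action plays the role of the reality condition in our Proposition~\ref{prop:stab}. The Baire category part of Theorem~\ref{thm:linear} is an analogue for K3 surfaces of the non-linearisability theorem of Filip--Tosatti \cite{FT} for rational surfaces.

Theorem~\ref{thm:main} and Lemma~\ref{lem:ahlfors} below have a consequence for positive currents. Fu and Ouyang \cite{FO} exhibited, on a Kummer surface, an irrational nef isotropic class that contains more than one closed positive current. Such classes turn out to be very common.

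\begin{coro}
On every K3 surface $X$ with $\rho(X)\leq 19$, the irrational lines spanned by a class that contains infinitely many smooth semipositive forms are dense in the non-empty interior of $\N(X)$.
\end{coro}

\paragraph{Organisation of the paper.} Section~\ref{sec:neck} gives the definitions and proves the stability result; the linear estimate it uses is in the appendix. Section~\ref{sec:exist} constructs the models and shows that every K3 surface contains Levi-flat hypersurfaces. Section~\ref{sec:dense} completes the proof of Theorem~\ref{thm:main}, and Section~\ref{sec:linear} proves Theorem~\ref{thm:linear}.

\section{Levi-flat hypersurfaces near a neck}\label{sec:neck}

We write $\sigma$ for a non-zero holomorphic $2$-form on a K3 surface, and identify $H_2$ with $H^2$ by Poincar\'e duality. Elliptic fibrations are not required to have a section. We use the following standard facts \cite[Chapters 2, 8 and 17]{Huy}. A class in the closed positive cone of $H^{1,1}(X,\R)$ is nef if and only if it is non-negative on all $(-2)$-curves. An orbit of the Weyl group contains at most one nef class. A non-zero nef integral class of square zero is a multiple of the fibre class of an elliptic fibration.

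\paragraph{Ahlfors classes.}
Let $M\subset X$ be transversely linear, with form $\eta$. If the leaves are dense, $\eta$ is unique up to a constant. Otherwise the leaves are the fibres of a map to the circle, and $[\eta]$ is proportional to an integral class. In both cases the line $\R[\eta]\subset H^1(M,\R)$ depends only on $M$. As in \cite{Leq}, the \emph{Ahlfors class} $\alpha(M)$ is the image of this line under
\[H^1(M,\R)\simeq H_2(M,\R)\longrightarrow H_2(X,\R)\simeq H^2(X,\R).\]
The image of $H_2(M,\R)$ is a rational isotropic subspace, because $M$ can be pushed off itself.

\begin{lem}\label{lem:ahlfors}
The hypersurface $M$ belongs to a one-parameter family of disjoint transversely linear Levi-flat hypersurfaces. The line $\alpha(M)$ belongs to $\N(X)$, and is spanned by a class containing infinitely many smooth semipositive forms. It is a rational line if and only if $M$ is not irrational, and the leaves then lie in fibres of an elliptic fibration.
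\end{lem}

\begin{proof}
The local primitives of $\eta$ are real-analytic CR functions. They extend to holomorphic submersions $w$, which differ from one another by real constants. So $dw$ and $\Im w$ are well defined near $M=\{\Im w=0\}$, and the nearby level sets of $\Im w$ give the family. Let $\chi\geq0$ be a bump function with small support, integral $1$ and $\chi(0)>0$. Then
\begin{equation}\label{eq:omega}
\omega=\chi(\Im w)\,d\Re w\wedge d\Im w
\end{equation}
is a non-zero closed semipositive $(1,1)$-form with $\omega\wedge\omega=0$. Its class does not depend on $\chi$ and spans $\alpha(M)$.

If the leaves are compact, $\alpha(M)$ is rational. Conversely, if $\alpha(M)$ is rational, it is spanned by the fibre class of an elliptic fibration $\pi$. For a K\"ahler form $\omega_0$ on $\PP^1$, the form $\omega\wedge\pi^*\omega_0$ is non-negative with integral zero, so it vanishes. Hence the leaves lie in fibres of $\pi$.
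\end{proof}

\paragraph{Levi-flat tori.}
A line $\R v$ in a real vector space with a lattice is \emph{Diophantine} if there are $C,\nu>0$ with $\operatorname{dist}(k,\R v)\geq C|k|^{-\nu}$ for all non-zero lattice vectors $k$.

\begin{lem}\label{lem:tori}
Let $M\subset X$ be an irrational Levi-flat torus. Then $H_2(M,\R)\to H_2(X,\R)$ is injective. If $\alpha(M)$ is Diophantine, then $M$ is linear.
\end{lem}

\begin{proof}
Identify $M$ with $\R^3/\Z^3$ so that $\eta$ is constant, and let $V_1,V_2$ be a basis of $\ker\eta$. Write $\sigma|_M=\eta\wedge\lambda$. On each leaf, $\lambda$ is closed, nowhere zero and of type $(1,0)$. So the functions $g_j=\lambda(V_j)$ satisfy $V_2g_1=V_1g_2$, and $\Im(\bar g_1g_2)$ never vanishes. For $k\in\Z^3\setminus\{0\}$ the real vector $(k(V_1),k(V_2))$ is non-zero, since $M$ is irrational. Hence there are $u_k\in\C$ such that the Fourier coefficients satisfy
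\[\hat g_j(k)=2\pi i\,k(V_j)\,u_k\qquad(j=1,2).\]
By Parseval's formula, only $k=0$ contributes to the mean of $\Im(\bar g_1g_2)$. The mean $\lambda_0$ of $\lambda$ is therefore an $\R$-linear isomorphism $\ker\eta\to\C$. It follows that the kernel of $[\sigma|_M]=[\eta\wedge\lambda_0]$ on $H_2(M,\R)$ is the line dual to $[\eta]$. This line has non-zero image $\alpha(M)$, which proves injectivity.

If $\alpha(M)$ is Diophantine, then so is $\R\eta$, by injectivity. Thus $u=\sum_{k\neq0}u_ke^{2\pi ik\cdot m}$ is real-analytic, and $\lambda=\lambda_0+du$ on the leaves. The map $m\mapsto m+\lambda_0^{-1}(u(m))$ preserves $\eta$ and pulls $\lambda_0$ back to $\lambda$ on the leaves. It is a local diffeomorphism homotopic to the identity, hence a diffeomorphism. It makes the complex structure of the leaves constant.
\end{proof}

\paragraph{Necks.}
Let $\tau$ be a holomorphic function on a strip $\{|\Im w|<r\}$ with $\Im\tau>0$ and $\tau(w+1)=\tau(w)+e$, where $e\in\Z$. Let $N_\tau$ be the quotient of $\C\times\{|\Im w|<r\}$ by the maps sending $(z,w)$ to $(z+1,w)$, $(z+\tau(w),w)$ and $(z,w+1)$.

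\begin{defn}
A \emph{neck} in a K3 surface is an open set biholomorphic to some $N_\tau$ on which $\sigma$ is a constant multiple of $dz\wedge dw$. Its \emph{core} is $M=\{\Im w=0\}$. The neck is \emph{flat} if $\tau\equiv i$.
\end{defn}

We parametrise the core by $(x,y,s)\mapsto(x+\tau(s)y,s)$. It is the quotient of $\R^3$ by the maps sending $(x,y,s)$ to
\[(x+1,y,s),\qquad(x,y+1,s),\qquad(x-ey,y,s+1).\]
This is a torus if $e=0$ and a Heisenberg nilmanifold otherwise. It contains the $2$-tori $T_1=\{s=0\}$ and $T_2=\{y=0\}$. Put
\[\theta=dx+es\,dy,\qquad\tau_0(s)=\tau(s)-es,\qquad\lambda=dx+\tau(s)\,dy=\theta+\tau_0\,dy.\]
These are well defined on $M$. The same formulas define a quotient of $\C^3$ which complexifies $M$, and the sets
\[M_\varepsilon=\{|\Im y|<\varepsilon,\ |\Im s|<\varepsilon,\ |\Im x+e\Re s\,\Im y|<\varepsilon\}\]
form a basis of neighbourhoods of $M$ in it.

Call $p=(p_1,p_2)\in\R^2$ \emph{admissible} if the neck is flat or $p_1=0$. For such $p$, the form
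\[\eta_p=ds+p_1\,dx+p_2\,dy\]
is closed on $M$. Its kernel is spanned by the commuting vector fields
\[V_1=\partial_x-p_1\partial_s,\qquad V_2=\partial_y-es\,\partial_x-p_2\partial_s,\]
which satisfy $\lambda(V_1)=1$, $\lambda(V_2)=\tau_0$ and $V_1\tau_0=0$. The next lemma, proved in the appendix, expresses the absence of small divisors.

\begin{lem}\label{lem:linear}
For every small $\varepsilon>0$ there is a Banach algebra $\B$ of holomorphic functions on $M_\varepsilon$ with the following properties.
\begin{enumerate}
\item We have $\sup_{M_\varepsilon}|F|\leq\norm F$ for $F\in\B$. Restriction maps the bounded holomorphic functions on $M_{2\varepsilon}$ continuously into $\B$.
\item For every small admissible $p$ there is a linear operator $S_p$ on $\B$, with norm bounded independently of $p$, such that $(V_2-\tau_0V_1)S_ph=V_1h$ for all $h\in\B$.
\end{enumerate}
\end{lem}

\paragraph{Stability.}
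Let $(Y_t,\sigma_t)_{t\in\Delta}$ be a holomorphic family of K3 surfaces over a ball, and suppose that $Y_0$ contains a neck with core $M$. If the neck is flat, put $\Delta'=\Delta$. Otherwise let $\Delta'$ be the set of $t$ for which the ratio $\int_{T_1}\sigma_t\big/\int_{T_2}\sigma_t$ is real.

\begin{prop}\label{prop:stab}
For $t\in\Delta'$ close to $0$ there are an admissible $p(t)$, continuous in $t$, and a real-analytic embedding $K_t\colon M\to Y_t$, which tends to the inclusion in the $C^1$ topology as $t\to0$, such that $K_t(M)$ is Levi-flat with foliation defined by $\eta_{p(t)}$.
\end{prop}

\begin{proof}
A real $2$-plane on which $\sigma_t$ vanishes is a complex line. So it suffices to solve
\begin{equation}\label{eq:goal}
\eta_{p(t)}\wedge K_t^*\sigma_t=0.
\end{equation}
We normalise $\sigma_t$ by $\int_{T_2}\sigma_t=1$, so that $\sigma_0=dz\wedge dw$ on the neck.

\emph{Transverse discs.} By Grauert \cite{Gra}, $M$ has arbitrarily small Stein neighbourhoods $\mathfrak M$ in its complexification which retract by deformation onto $M$. For a small disc $D$, define
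\[\Psi_0\colon\mathfrak M\times D\to Y_0,\qquad(x,y,s,\zeta)\mapsto(x+\tau(s+\zeta)y,\ s+\zeta).\]
Let $\mathscr Y$ be the total space of the family. The graph of $\Psi_0$ has a Stein neighbourhood in $\mathfrak M\times D\times\mathscr Y$, by Siu \cite{Siu}. On it, the coordinate vector fields of $\Delta$ lift to holomorphic vector fields tangent to the factor $\mathscr Y$. After shrinking $\mathfrak M$, $D$ and $\Delta$, their flows extend $\Psi_0$ to a holomorphic family of maps $\Psi_t\colon\mathfrak M\times D\to Y_t$. (This standard device is also used in \cite{OAI}.) Since $\sigma_t$ is closed,
\begin{equation}\label{eq:homotopy}
\Psi_t^*\sigma_t=\beta_t+d\Theta_t,\qquad\Theta_t(\zeta)=\int_0^\zeta\iota_{\partial_\zeta}\Psi_t^*\sigma_t\;d\zeta',
\end{equation}
where $\beta_t$ is the restriction of $\Psi_t^*\sigma_t$ to $\zeta=0$. Here $\Theta_t(\zeta)$ is a holomorphic $1$-form on $\mathfrak M$ depending holomorphically on $(t,\zeta)$. We have $\beta_0=\lambda\wedge ds$ and $\Theta_0(\zeta)=-\zeta\lambda+O(\zeta^2)$.

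\emph{Choice of the foliation.} The group $H^2(M,\C)$ is spanned by the classes of $\theta\wedge ds$, $\theta\wedge dy$ and $dy\wedge ds$, and the last one vanishes if $e\neq0$. By our normalisation, $\beta_t$ is cohomologous to
\[\beta'_t=\beta_0+B_t\,\theta\wedge dy+C_t\,dy\wedge ds,\]
where $B_t=\int_{T_1}\sigma_t$ and $C_t$ are continuous and vanish at $t=0$. For admissible $p$,
\[\eta_p\wedge\beta_t'=\bigl(B_t+p_1(\tau_0+C_t)-p_2\bigr)\,\theta\wedge dy\wedge ds.\]
If the neck is flat, then $\tau_0=i$, and this vanishes for a unique real pair $p(t)$. Otherwise $B_t$ is real for $t\in\Delta'$, and we take $p(t)=(0,B_t)$. In both cases $p(t)$ is continuous and $p(0)=0$. We write $\eta$ for $\eta_{p(t)}$.

On the Stein manifold $\mathfrak M$, a closed holomorphic $2$-form with zero periods has a holomorphic primitive. The open mapping theorem for Fr\'echet spaces then gives holomorphic $1$-forms $b_t$ with $\beta_t=\beta'_t+db_t$ and $b_t\to0$ locally uniformly as $t\to0$.

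\emph{The fixed point.} Choose $\varepsilon$ with $M_{2\varepsilon}$ relatively compact in $\mathfrak M$, and take $\B$ from Lemma~\ref{lem:linear}. We look for $K_t(m)=\Psi_t(m,f(m))$ with $f\in\B$ small. By \eqref{eq:homotopy}, equation \eqref{eq:goal} becomes
\begin{equation}\label{eq:goal2}
\eta\wedge d\bigl(R_t(f)-f\lambda\bigr)=0,\qquad\text{where }R_t(\zeta)=b_t+\Theta_t(\zeta)+\zeta\lambda .
\end{equation}
For a $1$-form $R$ whose coefficients in the coframe $(\theta,dy,ds)$ lie in $\B$, put
\[h=R(V_2)-\tau_0R(V_1),\qquad g=S_{p(t)}h,\qquad L_t(R)=R(V_1)-g.\]
The operators $L_t$ are uniformly bounded. The form $A=R-L_t(R)\lambda$ satisfies $A(V_1)=g$ and $A(V_2)=\tau_0g+h$, so
\[dA(V_1,V_2)=V_1(\tau_0g+h)-V_2g=0.\]
Thus every solution of $f=L_t(R_t(f))$ solves \eqref{eq:goal2}.

Expand $R_t(\zeta)=\sum_jR_{t,j}\zeta^j$. Cauchy's inequalities give $\norm{R_{t,j}}\leq C\delta^{-j}$, with $C,\delta>0$ independent of $t$. Moreover $R_{t,0}$ and $R_{t,1}$ tend to $0$ with $t$. Since $\B$ is a Banach algebra, for small $t$ the map $f\mapsto L_t(R_t(f))$ is $\frac12$-Lipschitz on a fixed small ball of $\B$, and its value at $0$ tends to $0$. It therefore has a fixed point $f_t$, with $\norm{f_t}\to0$. The corresponding map $K_t$ is real-analytic and $C^1$-close to the inclusion, so it is an embedding.
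\end{proof}

\section{Existence of Levi-flat hypersurfaces}\label{sec:exist}

\paragraph{Periods.}
Let $\Lambda$ be the K3 lattice, and let
\[\D=\{[\sigma]\in\PP(\Lambda_\C):q(\sigma)=0,\ q(\sigma,\bar\sigma)>0\}.\]
A point $\xi\in\D$ is the same as an oriented positive plane $P(\xi)\subset\Lambda_\R$. We write $\Qu(\xi)$ for the quadric of isotropic lines in $P(\xi)^\perp$. The plane $P(\xi)$ is rational exactly when the Picard number is $20$.

We use the Torelli theorems in the following form \cite[Chapters 6--8]{Huy}. The base of the universal deformation of a marked K3 surface is identified with an open subset of $\D$. If $\iota\colon H^2(Y,\Z)\to H^2(X,\Z)$ is a Hodge isometry, there is a biholomorphism $X\to Y$ inducing $\pm w\circ\iota$ for some $w$ in the Weyl group of $X$. It can be chosen to induce $\iota$ if $\iota$ sends a K\"ahler class to a K\"ahler class.

Let $R\subset\Lambda_\Q$ be either $0$ or a line $\Q\ell$, where $\ell\in\Lambda$ is primitive and $q(\ell)=2d>0$. Put $\D_R=\{\xi\in\D:R\subset P(\xi)\}$.

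\paragraph{The models.}
Each $\D_R$ contains an open set to which the stability result applies.

\begin{prop}\label{prop:models}
There are a non-empty open subset $B$ of $\D_R$ and a continuous map $a\colon B\to\PP(\Lambda_\R)$ such that every $\xi\in B$ is the period of a marked K3 surface containing a transversely linear Levi-flat hypersurface of Ahlfors class $a(\xi)$. This hypersurface is a Levi-flat torus if $R=0$ or $d\geq2$, and a Heisenberg nilmanifold if $d=1$.
\end{prop}

\begin{proof}
We apply Proposition~\ref{prop:stab} to the universal deformation of a marked surface $Y$ with a neck and with period in $\D_R$. The Ahlfors class of $K_t(M)$ is the image of $[\eta_{p(t)}]$ under a fixed linear map, so it is continuous in $t$. It remains to choose $Y$ so that $\Delta\cap\D_R\subset\Delta'$.

If $R=0$, take the Kummer surface of $(\C/\Z[i])^2$. The region where the second coordinate has imaginary part in $(0,\frac12)$ is disjoint from its negative, and gives a flat neck.

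Now let $R=\Q\ell$. Let $J=j/1728$ be the normalised modular function. For large $\nu>0$, put $J_1=J(i\nu)$ and $J_2=J(id\nu)$, and let $Y$ be the elliptic K3 surface
\[y^2=x^3-3\sqrt[3]{J_1J_2}\,x+u+u^{-1}-2\sqrt{(J_1-1)(J_2-1)}.\]
This is Inose's surface. Its transcendental lattice is Hodge isometric to that of
\[\C/(\Z+i\nu\Z)\times\C/(\Z+id\nu\Z);\]
see \cite{SI,Ino}, and \cite[\S2]{KuU} for this form of the equation. On the product, write $z_1=x_1+i\nu y_1$ and $z_2=x_2+id\nu y_2$. Then
\[\nu^{-1}\Im(dz_1\wedge dz_2)=dy_1\wedge dx_2+d\cdot dx_1\wedge dy_2\]
is a primitive integral class of square $2d$. So $P(Y)$ contains such a class. The group $O(\Lambda)$ is transitive on primitive vectors of given square \cite[Chapter 14]{Huy}, so we may mark $Y$ in such a way that this class is $\ell$.

After rescaling $x$ and $y$, the equation of $Y$ becomes
\[y^2=(x+1)^2(x-2)+\kappa(u),\qquad\kappa(u)=2-2\sqrt{(1-J_1^{-1})(1-J_2^{-1})}+\frac{u+u^{-1}}{\sqrt{J_1J_2}},\]
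and we take $\sigma=dx\wedge du/(uy)$. Consider the annulus $2<|u|<3$ and let $\nu\to\infty$, so that $J_1\to\infty$. If $d=1$, then $J_1\kappa=(u+1)^2/u$. If $d\geq2$, then $J_2/J_1\to\infty$ and $J_1\kappa\to1$ uniformly. So on the annulus $\kappa$ tends uniformly to $0$ and does not vanish. Its winding number $e$ is $1$ if $d=1$, and $0$ if $d\geq2$.

The curve $y^2=(x+1)^2(x-2)+\kappa$ is nodal for $\kappa=0$. The period $\varphi(\kappa)$ of $dx/y$ on the vanishing cycle is holomorphic and non-zero near $\kappa=0$. The period lattice is $\varphi\cdot(\Z+\tau\Z)$, where $\tau-\frac1{2\pi i}\log\kappa$ is holomorphic near $0$. On the annulus put
\[I=\oint\varphi(\kappa(u))\frac{du}u,\qquad dw=\frac{\varphi(\kappa(u))}{I}\,\frac{du}u .\]
As $\nu\to\infty$, we have $I\to2\pi i\varphi(0)$ and $dw\to du/(2\pi iu)$. Thus, for large $\nu$ and a suitable additive constant in $w$, the function $e^{2\pi iw}$ is a coordinate on a smaller annulus, and its image contains the unit circle. Let $z=\varphi^{-1}\int dx/y$ along the fibres, starting from the zero section. Then $\sigma=I\,dz\wedge dw$, and we have a neck with the required value of $e$.

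We claim that $\ell$ is orthogonal to $T_1$ and $T_2$ for large $\nu$. For the fibre $T_1$ this is clear. Write $\ell=\Re(\mu\sigma)$ with $\mu\in\C$, so that $4d=|\mu|^2q(\sigma,\bar\sigma)$. Since $\Im\tau\to\infty$ uniformly on the annulus, we have $q(\sigma,\bar\sigma)\to\infty$, and hence $\mu\to0$. The integer $q(\ell,T_2)$ has modulus at most $|\mu I|$, so it vanishes for large $\nu$. Fix such a $\nu$.

For $t\in\Delta\cap\D_R$ we have $\ell=\Re(\mu_t\sigma_t)$ for some $\mu_t\neq0$. By the claim, both periods of $\mu_t\sigma_t$ on $T_1$ and $T_2$ are purely imaginary. So $t\in\Delta'$.
\end{proof}

\paragraph{Orbits.}
Fix $\xi\in\D$ such that $P=P(\xi)$ is not rational, and let $R=P\cap\Lambda_\Q$. Let $G$ be the identity component of the subgroup of $O(\Lambda_\R)$ fixing $R$ pointwise. It is isomorphic to $SO^\circ(3,19)$ or $SO^\circ(2,19)$, it acts transitively on $\D_R$, and $\Gamma=G\cap O(\Lambda)$ is a lattice in it. Let $H=SO^\circ(P^\perp)\subset G$. The following lemma is contained in Verbitsky's work \cite[\S2]{Ver2}; we recall the argument.

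\begin{lem}\label{lem:ratner}
The set $\Gamma H$ is dense in $G$.
\end{lem}

\begin{proof}
The group $H$ is generated by unipotent elements. By Ratner's theorem \cite{Rat}, $\overline{\Gamma H}=\Gamma L$ for a closed connected group $L$ with $H\subset L\subset G$ in which $\Gamma\cap L$ is a lattice. By \cite[Theorem 2.1]{Ver2}, the Lie algebra of $L$ is $\mathfrak{so}(F^\perp)$ for some subspace $F\subset P$, or else $\mathfrak{so}(P^\perp)\oplus\mathfrak{so}(P)$, in which case we put $F=P$. By Borel's density theorem, the non-compact simple factor $\mathfrak{so}(F^\perp)$ is defined over $\Q$. So $F$ is rational. Hence $F\subset R_\R$ and $L=G$.
\end{proof}

In particular the orbit $\Gamma\xi$ meets $B$. By the Torelli theorem, every K3 surface with $\rho\leq19$ therefore contains a transversely linear Levi-flat hypersurface. If $\rho=20$, the lattice $\NS(X)$ represents zero by Meyer's theorem, so $X$ is elliptic. The preimage of a small circle of regular values is then a Levi-flat torus, whose Ahlfors class is spanned by the fibre. Together with Lemma~\ref{lem:ahlfors}, this proves that every K3 surface contains infinitely many transversely linear Levi-flat hypersurfaces.

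\section{Density of the Ahlfors classes}\label{sec:dense}

\paragraph{Expanding translates.}
We keep the notation $\xi,R,G,\Gamma,H$, and take $B$ and $a$ from Proposition~\ref{prop:models}. Lequen obtains density from the ergodicity of a geodesic flow. To treat a given period we use instead the following theorem of Shah \cite{Sha}. Let $\Gamma$ be a lattice in a Lie group $G$, and let $H\subset G$ be a non-compact simple subgroup with $\Gamma H$ dense. Let $b\in H$ be such that $\operatorname{Ad}b$ is semisimple and generates an unbounded group, and put $U=\{u\in H:b^nub^{-n}\to1\text{ as }n\to+\infty\}$. Then $\bigcup_{n\geq n_0}\Gamma\Omega b^n$ is dense in $G$, for every non-empty open $\Omega\subset U$ and every $n_0$.

\begin{prop}\label{prop:dense}
The lines $\gamma^{-1}a(\gamma\xi)$, for $\gamma\in\Gamma$ with $\gamma\xi\in B$, are dense in $\Qu(\xi)$.
\end{prop}

\begin{proof}
For $g\in G$ with $g\xi\in B$, put $c(g)=g^{-1}a(g\xi)\in\Qu(\xi)$. This is a continuous map on a non-empty open subset of $G$; fix $g_0$ in that subset. The quadric $\Qu(\xi)$ is the boundary of the hyperbolic space on which $H$ acts. Given $v\in\Qu(\xi)$, choose a hyperbolic translation $b\in H$ with attracting point $v$ and with repelling point different from $c(g_0)$.

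By Lemma~\ref{lem:ratner} and Shah's theorem, there are $\gamma_k\in\Gamma$, $u_k\to1$ in $U$ and $n_k\to+\infty$ such that $g_k=\gamma_ku_kb^{n_k}\to g_0$. As $H$ fixes $\xi$, we have $\gamma_k\xi=g_k\xi\in B$ for large $k$, and
\[\gamma_k^{-1}a(\gamma_k\xi)=u_kb^{n_k}c(g_k).\]
The points $c(g_k)$ stay away from the repelling point of $b$, so the right-hand side tends to $v$.
\end{proof}

\paragraph{The nef boundary.}
To pass from $\Qu(X)$ to $\N(X)$ we need two facts about the latter.

\begin{lem}\label{lem:nef}
If $\rho(X)\leq19$, the interior of $\N(X)$ in $\Qu(X)$ is non-empty, and every irrational point of $\N(X)$ lies in its closure. If $\rho(X)=20$, the rational points of $\N(X)$ are dense in $\N(X)$.
\end{lem}

\begin{proof}
Suppose that $\rho(X)\leq19$, and let $t\neq0$ be a real $(1,1)$-class orthogonal to $\NS(X)$. The set $O$ of classes $\kappa+st$, with $\kappa$ K\"ahler and $s\in\R$, is open, and its elements are positive on all $(-2)$-curves. So the non-zero points of $O$ on the boundary of the positive cone give interior points of $\N(X)$. There are such points: if $\kappa\notin\R t$, the line $\kappa+\R t$ leaves the positive cone.

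Let $v$ be a nef class spanning an irrational point of $\N(X)$. We can choose $t\notin\R v$. Indeed, otherwise $\NS(X)_\R=v^\perp$, and $\R v$ would be the radical of $\NS(X)_\R$, hence rational. As the signature is $(1,19)$, either $q(v,t)\neq0$ or $q(t)<0$. So there are arbitrarily small $s$ with $q(v+st)<0$. For such an $s$ and small $\varepsilon>0$,
\[q(v+\varepsilon\kappa)>0>q(v+\varepsilon\kappa+st).\]
Thus $O$ contains isotropic classes arbitrarily close to $v$.

Suppose now that $\rho(X)=20$. The group $O(\NS(X))$ acts on hyperbolic space with finite covolume and at least one cusp. By reduction theory \cite{Bor}, there is therefore a constant $C$ with the following property: for every $x$ in the positive cone, there is a non-zero integral isotropic $f$ in the closed positive cone with $q(f,x)\leq C\sqrt{q(x)}$. Let $v$ be nef and isotropic, let $\kappa$ be an ample integral class, and take $x=v+\varepsilon\kappa$. If $f$ is negative on a $(-2)$-curve, the reflection in that curve decreases the positive integer $q(f,\kappa)$ and does not increase $q(f,x)$. So we may assume that $f$ is nef. Then $0\leq q(f,v)\leq C\sqrt{q(x)}$, which tends to $0$ with $\varepsilon$. Any limit of $f/q(f,\kappa)$ is a non-zero isotropic class orthogonal to $v$, and is thus proportional to $v$.
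\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(1)} and \textup{(2)}]
Suppose that $\rho(X)\leq19$. Mark $X$, let $\xi$ be its period, and let $v$ be an interior point of $\N(X)$ outside $\PP(\NS(X)_\R)$. Such points are dense in the interior. By Proposition~\ref{prop:dense}, $v$ is a limit of lines $v_k=\gamma_k^{-1}a(\gamma_k\xi)$, which for large $k$ are irrational and lie in $\N(X)$. By the Torelli theorem, $X$ is biholomorphic to the surface of period $\gamma_k\xi$ given by Proposition~\ref{prop:models}. So it contains a copy $M_k$ of the hypersurface of that proposition, with $\alpha(M_k)=w_kv_k$ for some $w_k$ in the Weyl group. Both $v_k$ and $w_kv_k$ are nef, so they are equal. By Lemma~\ref{lem:ahlfors}, $M_k$ is irrational. With Lemma~\ref{lem:nef}, this proves the first half of (2).

For any $X$, a rational point of $\N(X)$ is spanned by the fibre class of an elliptic fibration, so it is an Ahlfors class. Density in (1) now follows from Lemma~\ref{lem:nef} in all cases.

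Finally let $\rho(X)=20$, and let $M$ be transversely linear. The image of $H_2(M,\R)$ meets $H^{1,1}(X,\R)=\NS(X)_\R$ in a rational isotropic subspace containing $\alpha(M)$. This subspace has dimension at most one, so $\alpha(M)$ is rational and $M$ is not irrational.
\end{proof}

\paragraph{The obstruction to tori.}
The topological type of the hypersurfaces $M_k$ is given by Proposition~\ref{prop:models}. So the next result completes the proof of Theorem~\ref{thm:main}.

\begin{prop}
If $P(X)$ contains an integral class $\ell$ with $q(\ell)=2$, then $X$ contains no irrational Levi-flat torus.
\end{prop}

\begin{proof}
The reflection $r(x)=x-q(x,\ell)\ell$ is an integral isometry. It is the identity on $H^{1,1}$ and exchanges $H^{2,0}$ with $H^{0,2}$. The K\"ahler classes of the conjugate surface $\bar X$ are the negatives of those of $X$. By the Torelli theorem, $-r$ is therefore induced by an antiholomorphic diffeomorphism $c$ of $X$.

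Suppose that $M$ is an irrational Levi-flat torus. By Lemma~\ref{lem:tori}, the image $W$ of $H_2(M,\R)$ has dimension $3$, so it is a maximal isotropic subspace. The irrational Levi-flat torus $M'=c(M)$ has associated subspace $r(W)$, and $\alpha(M')=\alpha(M)$. Let $\omega$ and $\omega'$ be the forms \eqref{eq:omega} for $M$ and $M'$. The form $\omega\wedge\omega'$ is non-negative with integral zero, so it vanishes. Hence the two holomorphic foliations $dw=0$ and $dw'=0$ coincide near $M\cap M'$, and $M\cap M'$ is a closed union of leaves. Since the leaves are dense, either $M=M'$ or $M\cap M'=\varnothing$.

In the first case $r(W)=W$. In the second case $r(W)$ is orthogonal to $W$, and again $r(W)=W$ by maximality. Thus $q(x,\ell)\ell\in W$ for all $x\in W$. As $\ell$ is not isotropic, this forces $\ell\in W^\perp$. But $q$ is negative semidefinite on $W^\perp$, a contradiction.
\end{proof}

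\section{Linear hypersurfaces}\label{sec:linear}

\paragraph{The exceptional set is small.}
Let $\mathscr W$ be the countable set of rational isotropic subspaces of dimension $3$ of $\Lambda_\R$. For $W\in\mathscr W$ and $\xi\in\D$, the space $a_W(\xi)=W\cap P(\xi)^\perp$ is a line, because $P(\xi)^\perp$ has codimension $2$ and signature $(1,19)$. The map
\[a_W\colon\D\to\PP(W)\]
is real-analytic. It is equivariant under the stabiliser of $W$ in $SO^\circ(\Lambda_\R)$, which is transitive on $\PP(W)$, so it is a submersion. Its fibre over $\R f$ is $\D\cap f^\perp$.

Call a line \emph{Liouville} if it is neither rational nor Diophantine. For every $\nu$, a Liouville line in $W$ is within distance $|k|^{-\nu}$ of $\R k$ in $\PP(W)$ for infinitely many $k\in W\cap\Lambda$. So the Liouville lines form a subset of $\PP(W)$ of Hausdorff dimension $0$.

By Lemma~\ref{lem:tori}, the Ahlfors class of an irrational Levi-flat torus is $a_W(\xi)$ for some $W\in\mathscr W$, and the torus is linear unless this line is Liouville. Theorem~\ref{thm:main} therefore shows that $\xi\notin\E$ as soon as:
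\begin{enumerate}
\item[(a)] $P(\xi)^\perp$ contains no integral class of square $-2$;
\item[(b)] $P(\xi)$ is not rational and contains no integral class of square $2$;
\item[(c)] no $a_W(\xi)$ is Liouville.
\end{enumerate}
These conditions fail on sets of Hausdorff dimension at most $38$, $20$ and $38$ respectively. Hence $\dim\E\leq38$.

Now let $h\in\Lambda$ have positive square. Conditions (a) and (b) hold almost everywhere on $\D\cap h^\perp$, which has real dimension $38$. The map $a_W$ is not constant on a component of $\D\cap h^\perp$. Indeed, the corresponding planes $P(\xi)$ span $h^\perp$, so a constant value would be the non-isotropic line $\R h$. A non-constant real-analytic function pulls null sets back to null sets. Applying this to an affine coordinate of $a_W$, we see that (c) also holds almost everywhere. This proves the first half of Theorem~\ref{thm:linear}(3).

\paragraph{Isotrivial fibrations.}
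The leaves of a linear hypersurface are all isomorphic. When they are compact, this constrains the period. We view $\sigma$ as a linear form on $H_2(X,\Q)$.

\begin{lem}\label{lem:isotrivial}
Let $\pi\colon X\to\PP^1$ be an elliptic fibration of a K3 surface whose smooth fibres are all isomorphic. Let $A\subset H_2(X,\Q)$ be the orthogonal complement of the components of the fibres. Then either $X$ is a Kummer surface, or $\sigma(A)$ is stable under multiplication by $\mu=i$ or by $\mu=e^{2\pi i/3}$.
\end{lem}

\begin{proof}
If $j\neq0,1728$, the monodromy is contained in $\{\pm1\}$. So all singular fibres are of type $I_0^*$, and there are four of them because the Euler characteristic is $24$. They contain sixteen disjoint $(-2)$-curves, and $X$ is a Kummer surface by Nikulin's theorem \cite{Nik}.

Otherwise the local system $\mathscr H$ of first homology groups of the smooth fibres, over the set $C$ of regular values, is a $\Z[\mu]$-module for one of the two values of $\mu$. The space $A$ is the image of $H_2(\pi^{-1}(C),\Q)$, and the quotient of the latter by the fibre class is $H_1(C,\mathscr H_\Q)$. The period of a class in $H_1(C,\mathscr H_\Q)$ is obtained by integrating $\sigma$ first over cycles in the fibres, then along paths in $C$. The first integration is $\Z[\mu]$-linear, so $\sigma(A)$ is stable under $\mu$.
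\end{proof}

Let $X$ be the K3 surface with transcendental lattice $T=\left(\begin{smallmatrix}2&1\\1&4\end{smallmatrix}\right)$, which exists by \cite{SI}. It has $\rho(X)=20$. By Theorem~\ref{thm:main}(2) and Lemma~\ref{lem:ahlfors}, a linear Levi-flat hypersurface in $X$ would give an elliptic fibration as in Lemma~\ref{lem:isotrivial}. But $X$ is not a Kummer surface, since $T$ contains a vector whose square is not divisible by $4$. Moreover $\sigma(A)=\sigma(T_\Q)$ is a one-dimensional vector space over $\Q(\sqrt{-7})$, so it is not stable under $i$ or $e^{2\pi i/3}$. This proves the second half of Theorem~\ref{thm:linear}(3).

\begin{lem}\label{lem:generic}
Let $f\in\Lambda$ be primitive and isotropic. For almost every $\xi\in\D\cap f^\perp$, a K3 surface of period $\xi$ has an elliptic fibration with non-constant $j$-invariant, and its only irreducible curves are fibres.
\end{lem}

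\begin{proof}
For almost every $\xi$ we have $\NS(X)=\Z f$. Then $\pm f$ is the fibre class of an elliptic fibration, every irreducible curve is a fibre, and $X$ is not a Kummer surface. If $j$ is constant, Lemma~\ref{lem:isotrivial} gives rational vectors $b,b'\in f^\perp$ with $b\notin\Q f$ and $q(\sigma,b'-\mu b)=0$. As $b'-\mu b\notin\C f$, this places $\xi$ in one of countably many proper hyperplane sections of $\D\cap f^\perp$.
\end{proof}

\paragraph{The exceptional set is large.}
Let $Q_0\subset\D$ be a closed coordinate cube, identified with the unit cube of $\R^{40}$, over a neighbourhood of which there is a marked family $(Y_\xi)$. Fix a Hermitian metric on its total space. Let $n\geq1$, and let $h\colon H_2(\R^3/\Z^3,\Z)\to\Lambda$ be a homomorphism with isotropic image. Define $F(n,h)$ as the set of $\xi\in Q_0$ for which there exist:
\begin{itemize}
\item a real basis $(l_1,l_2,l_3)$ of $\C\times\R$, with $|l_j|\leq n$ and $|\det(l_1,l_2,l_3)|\geq1/n$;
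\item a holomorphic map $\Phi\colon\{(z,w)\in\C^2:|\Im w|<1/n\}\to Y_\xi$, periodic under the $l_j$, such that the singular values of $d\Phi$ lie in $[1/n,n]$ and the induced map $\R^3/\Z^3\to Y_\xi$ acts on $H_2$ by $h$.
\end{itemize}
By Ascoli's theorem $F(n,h)$ is compact. An analytic CR-isomorphism extends holomorphically to a neighbourhood. So if $Y_\xi$ contains a linear Levi-flat hypersurface, then $\xi$ lies in one of the countably many sets $F(n,h)$. Choose $W\in\mathscr W$ containing the image of $h$.

\begin{lem}\label{lem:fibres}
For a dense set of points $v\in\PP(W)$, the set $F(n,h)\cap a_W^{-1}(v)$ is null in the manifold $a_W^{-1}(v)$.
\end{lem}

\begin{proof}
Let $\xi\in F(n,h)$, and let $c\in H_2(\R^3/\Z^3,\R)$ be dual to the class of $dw$. Then $\pm h(c)$ is the class of a non-zero closed positive $(1,1)$-current, so it spans $a_W(\xi)$. If $h$ has rank at most $2$, then $F(n,h)$ misses the fibre over every $v$ outside the real span of the image of $h$.

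If $h$ has rank $3$, let $v$ be rational and suppose that $a_W(\xi)=v$. Then $\R c$ is rational. So the curves $\{w=\text{constant}\}$ close up to copies of a single elliptic curve $E$, and their images cover an open subset of $Y_\xi$. If $Y_\xi$ were as in Lemma~\ref{lem:generic}, uncountably many of its fibres would be isogenous to $E$, and $j$ would be constant. Hence $\xi$ belongs to the null set excluded in that lemma.
\end{proof}

By this lemma each $F(n,h)$ is nowhere dense. Covering $\D$ by countably many cubes and using the Torelli and Baire theorems, we see that $\E_0$ contains a dense $G_\delta$ set.

For the dimension we use Falconer's theorem on large intersections \cite{Fal}. Let $U_k\subset\R^N$ be countably many open sets, and suppose that their Hausdorff contents satisfy
\[\mathscr H^s_\infty(U_k\cap Q)\geq c_k(\operatorname{diam}Q)^s\]
for all dyadic cubes $Q$, with constants $c_k>0$. Then $\bigcap_kU_k$ has Hausdorff dimension at least $s$ in every non-empty open set.

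We check this hypothesis for $U=\R^{40}\setminus F(n,h)$ and $s=38$. A dyadic cube that is not contained in $Q_0$ contains a cube of half its size whose interior misses $Q_0$, so we may assume that $Q\subset Q_0$. One of the fibres given by Lemma~\ref{lem:fibres} meets the concentric cube of half the size of $Q$. Since $a_W$ is a submersion near the compact set $Q_0$, the part of this fibre inside $Q$ projects orthogonally onto a set containing a $38$-dimensional ball of radius $c\operatorname{diam}Q$, with $c>0$ independent of $Q$. Almost every point of this ball is the projection of a point of $U\cap Q$, and projections do not increase the content. This gives the required bound.

Thus $\dim(\E_0\cap Q_0)\geq38$ for every cube $Q_0$. Since $\E_0\subset\E$ and $\dim\E\leq38$, the proof of Theorem~\ref{thm:linear} is complete.

\appendix
\section*{Appendix: the linearised equation}

\begin{proof}[Proof of Lemma~\ref{lem:linear}]
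\emph{Flat necks.} Here $M=\R^3/\Z^3$ and $\tau_0=i$. Let $\B$ be the algebra of Fourier series for which
\[\norm F=\sum_{k\in\Z^3}|\hat F(k)|\,e^{2\pi\varepsilon(|k_1|+|k_2|+|k_3|)}\]
is finite. Property (1) follows from Cauchy's inequalities. On the $k$-th mode, $V_j$ acts as multiplication by $2\pi i\delta_j$, where $\delta_j=k_j-p_jk_3$ is real. Let $S_p$ multiply this mode by $\delta_1/(\delta_2-i\delta_1)$ if $(\delta_1,\delta_2)\neq(0,0)$, and by $0$ otherwise. This solves the equation, and the multiplier has modulus at most $1$.

\emph{Other necks.} Here $p_1=0$. Expand a holomorphic function on $M_\varepsilon$ as $F=\sum_nF_n(y,s)e^{2\pi inx}$. The coefficients are holomorphic for $|\Im y|,|\Im s|<\varepsilon$ and satisfy
\begin{equation}\label{eq:quasi}
F_n(y+1,s)=F_n(y,s),\qquad F_n(y,s+1)=e^{2\pi iney}F_n(y,s).
\end{equation}
Put $\varpi_n(y,s)=e^{2\pi ne\Re s\,\Im y}$, so that $\varpi_n|F_n|$ is periodic in both variables. Let $\B$ be the space of functions for which
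\[\norm F=\sum_{n\in\Z}e^{2\pi\varepsilon|n|}\sup_{|\Im y|,|\Im s|<\varepsilon}\varpi_n|F_n|\]
is finite. It is a Banach algebra because $\varpi_{n+n'}=\varpi_n\varpi_{n'}$, and $\sup_{M_\varepsilon}|F|\leq\norm F$ by the definition of $M_\varepsilon$. If $F$ is bounded and holomorphic on $M_{2\varepsilon}$, Cauchy's inequality in $x$ gives $\varpi_n|F_n|\leq e^{-4\pi\varepsilon|n|}\sup|F|$. This proves (1).

On the $n$-th mode, the equation $(V_2-\tau_0V_1)g=V_1h$ reads
\[\bigl(\partial_y-p_2\partial_s-2\pi in\,\tau(s)\bigr)g_n=2\pi in\,h_n.\]
Put $g_0=0$. For $n\neq0$, put
\[g_n(y,s)=2\pi in\int_0^{\operatorname{sign}(n)\infty}\exp\Bigl(2\pi in\int_0^u\tau(s+p_2u')\,du'\Bigr)\,h_n(y-u,s+p_2u)\,du.\]
Let $m>0$ be the minimum of the periodic function $\Im\tau$ on $\{|\Im s|\leq\varepsilon\}$, and suppose that $|ep_2|\varepsilon\leq m/2$. The exponential in the integrand has modulus at most $e^{-2\pi m|nu|}$, while
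\[\frac{\varpi_n(y,s)}{\varpi_n(y-u,s+p_2u)}\leq e^{2\pi|ep_2|\varepsilon|nu|}\leq e^{\pi m|nu|}.\]
So the integral converges locally uniformly, and
\[\sup\varpi_n|g_n|\leq2\pi|n|\int_0^\infty e^{-\pi m|n|u}\,du\cdot\sup\varpi_n|h_n|=\frac2m\sup\varpi_n|h_n|.\]
Differentiating along the line $u\mapsto(y-u,s+p_2u)$ shows that $g_n$ solves the equation. It satisfies \eqref{eq:quasi} because $h_n$ does and $\tau(s+1)=\tau(s)+e$. Thus $S_ph=\sum_ng_ne^{2\pi inx}$ defines the required operator, of norm at most $2/m$.
\end{proof}

\end{document}
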